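# A counterexample to Sambarino's question on Borel Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sambarino asked whether every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ is virtually free or virtually a closed surface group. We show that the answer is no. For every $d\equiv7\pmod 8$, the group $\mathrm{SL}(d,\mathbb R)$ contains a Borel Anosov free product of a closed surface group with $\mathbb Z$. Dimension $7$ is the smallest possible.

## 1. Introduction

A representation $\rho$ of a finitely generated group into $\mathrm{SL}(d,\mathbb R)$ is *Borel Anosov* if all ratios of consecutive singular values of $\rho(\gamma)$ grow exponentially with the word length of $\gamma$. The group is then hyperbolic, and its boundary embeds in the manifold of full flags. The image is the *limit set*. Any two distinct flags $F,G$ in it are *transverse*, meaning $F^k\cap G^{d-k}=0$ for all $k$ [L, GW, BPS].

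Free groups admit such representations, and so do surface groups. The surface group examples include Hitchin representations [L], the reducible examples of Barbot [B] and Stecker–Treib [ST], and the recent examples of Yao–Zhang [YZ].

**Question** (Sambarino, see [CT]). Is every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ virtually free or virtually a closed surface group?

The previous results are all affirmative:

- Canary–Tsouvalas [CT] treated $d=3,4$.
- Tsouvalas [T] treated $d\equiv 2\pmod 4$.
- Dey [D] treated all $d\not\equiv0,\pm1\pmod 8$ with $d\ne5$.
- Dey–Greenberg–Riestenberg [DGR] treated subgroups of $\mathrm{Sp}(2n,\mathbb R)$.

For the remaining residues, Evans–Riestenberg [ER] constructed transverse spheres of dimension at least two, but these do not come with Anosov groups. To my knowledge no counterexample was known in any dimension.

**Theorem A.** *For every $d\equiv 7\pmod 8$, the group $\mathrm{SL}(d,\mathbb R)$ contains a Borel Anosov subgroup isomorphic to $\pi_1(S')*\mathbb Z$, where $S'$ is a closed orientable surface of genus at least $2$.*

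This group contains a closed surface group and has infinitely many ends. It is therefore neither virtually free nor virtually a surface group. Theorem A follows from the next result and a combination theorem.

**Theorem B.** *Let $S$ be a closed orientable surface of genus at least $2$, and let $m\ge1$. There is a representation $\pi_1(S)\to \mathrm{SO}(4m,4m-1)\subset \mathrm{SL}(8m-1,\mathbb R)$ which is Borel Anosov, and a full flag of $\mathbb R^{8m-1}$ transverse to its entire limit set.*

Section 7 includes a short proof of Dey's restriction that also covers $d=5$, so the dimension $7$ is sharp. The cases $d\equiv 0,1\pmod 8$ and the case of one-ended groups are not settled here.

**Method.** We deform the sum of $2m$ copies of a Fuchsian representation into $\mathrm{SO}(2,1)$ and $2m-1$ trivial lines. Each trivial line is used to couple two consecutive copies. Convexity of length along a Weil–Petersson geodesic opens all the missing gaps: at second order in the expanding directions (§4), and at first order in the neutral directions (§5). The limit set then lies near an explicit compact set, and we find a flag transverse to that set (§6).

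The first-order analysis uses Margulis invariants averaged over invariant measures, as in [GLM]. It also uses the passage from affine to orthogonal deformations, as in [DGK, DZ]. A positive second variation was used to open gaps in a different construction in [YZ].

## 2. Tools

### Lengths

Let $\mathfrak s=\mathfrak{sl}_2(\mathbb R)$ with the form $\langle A,B\rangle=\frac12\operatorname{tr}AB$, of signature $(2,1)$. Put
$$E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad a_s=\exp(sH/2).$$

Write $S$ as the orientation cover of a closed non-orientable surface with fundamental group $\hat\Gamma\supset\Gamma=\pi_1(S)$. The Teichmüller space of that surface has positive dimension and is the fixed set of a Weil–Petersson isometry of the Teichmüller space of $S$. So it contains a nonconstant Weil–Petersson geodesic. Let $\sigma_t:\hat\Gamma\to\mathrm{PGL}_2(\mathbb R)$ be a smooth family of holonomies along it, and let $\ell_t(\gamma)$ be the translation length of $\sigma_t(\gamma)$.

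Wolf's formula [W, Theorem 1.1] expresses $\ell_0''(\gamma)$ as a nonnegative term plus the integral along $\gamma$ of $-2(\Delta-2)^{-1}\|\Phi\|^2$. Here $\Phi\neq0$ is the quadratic differential tangent to the geodesic. This function is positive on the compact surface $S$, by the strong maximum principle. Hence there is $c_0>0$ with
$$\ell_0''(\gamma)\ge c_0\,\ell_0(\gamma)\qquad(\gamma\in\Gamma).\tag{1}$$

Let $u_t(\gamma)=2\sigma_t'(\gamma)\sigma_t(\gamma)^{-1}\in\mathfrak s$. This is a group cocycle for $\operatorname{Ad}\sigma_t$. If $\sigma_t(\gamma)=g\,a_{\ell_t(\gamma)}g^{-1}$, differentiation gives
$$\langle u_t(\gamma),\operatorname{Ad}_gH\rangle=\ell_t'(\gamma).\tag{2}$$

### Linear cocycles

Identify $\Gamma$ with $\sigma_0(\Gamma)$. Let $M=\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$, with geodesic flow $\phi_sx=xa_s$. A *cocycle* is a continuous map $A:M\times\mathbb R\to\mathrm{GL}(W)$ with $A(x,s+s')=A(x,s)A(\phi_sx,s')$.

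A continuous invariant splitting $U_1\oplus\dots\oplus U_k$ of $M\times W$ is *dominated* if
$$|A(x,s)v'|\le Ce^{-cs}|A(x,s)v|$$
for some $C,c>0$, all $s\ge0$, and all unit vectors $v\in U_i(\phi_sx)$, $v'\in U_{i+1}(\phi_sx)$. We use three standard facts [R, BG, L, BPS].

- **(D1)** A dominated splitting is determined by its ranks. It persists under perturbation and depends smoothly on parameters in the uniform topology.
- **(D2)** Suppose that for some $T>0$ all matrices $\Lambda^kA(x,T)$ have positive entries. Then there is a dominated splitting $U_1\oplus U_2$ where $U_1$ has rank $k$ and positive Plücker coordinates.
- **(D3)** Let $\Psi:\mathrm{PSL}_2(\mathbb R)\to\mathrm{GL}(d,\mathbb R)$ be continuous, with $\Psi(\gamma x)=\rho(\gamma)\Psi(x)$. Then $\rho$ is Borel Anosov if and only if the cocycle $\Psi(x)^{-1}\Psi(xa_s)$ has a dominated splitting into lines $U_i$. In that case the limit set consists of the flags $\big(\Psi(x)(U_1\oplus\dots\oplus U_k)(x)\big)_k$, for $x\in\mathrm{PSO}(2)$.

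### Additive cocycles

An *additive cocycle* is a continuous map $z:M\times\mathbb R\to\mathbb R^k$ with $z(x,s+s')=z(x,s)+z(\phi_sx,s')$. Throughout, $\mu$ denotes a flow-invariant probability measure. For a time $T>0$ that will be clear from context, put
$$\hat z(x)=z(x,T)/T,\qquad \bar z(\mu)=\int\hat z\,d\mu .$$
The *average* $\bar z(\mu)$ does not depend on $T$. For the measure on a closed orbit of length $\ell$, it is the *period* $z(x,\ell)$ divided by $\ell$. Such measures are dense among all $\mu$ [S], so periods determine averages.

Taking weak limits of the measures carried by long orbit segments gives:

- **(Av)** As $T\to\infty$, the distance from $\hat z(x)$ to the compact set $\{\bar z(\mu)\}_\mu$ tends to $0$, uniformly in $x$.

## 3. A family of representations

Put $n=2m$ and $d=4n-1$. Let
$$V=\mathfrak s_1\oplus\dots\oplus\mathfrak s_n\oplus\mathbb Re_1\oplus\dots\oplus\mathbb Re_{n-1}$$
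be an orthogonal sum, where the $\mathfrak s_i$ are copies of $\mathfrak s$ and $\langle e_j,e_j\rangle=-1$. Its signature is $(4m,4m-1)$.

Let $\tau:\mathrm{PGL}_2(\mathbb R)\to\mathrm{SO}(V)$ act by $\operatorname{Ad}$ on each $\mathfrak s_i$ and fix each $e_j$. Put $\rho_0=\tau\circ\sigma_0$. The eigenspaces of $\tau(a_s)$ for $e^s,1,e^{-s}$ are
$$W^+=\operatorname{span}(E_i),\qquad W^0=\operatorname{span}(H_i,e_j),\qquad W^-.$$

For $v\perp e_j$, let $v\wedge e_j\in\mathfrak{so}(V)$ send $e_j$ to $v$, and send $w\perp e_j$ to $\langle v,w\rangle e_j$. Let $\kappa_j$ be the reflection that negates $e_j$. Let $\iota_j$ act by $-1$ on $\mathfrak s_1,\dots,\mathfrak s_j,e_1,\dots,e_{j-1}$ and by $+1$ on the other summands.

We first define a curve of representations $\pi^j_\varepsilon$ through $\rho_0$. Identify the space of $2\times2$ matrices, with the form $-\det$, isometrically with a subspace of $V$ by
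$$A+cI\longmapsto (A,A)/\sqrt2+ce_j\in\mathfrak s_j\oplus\mathfrak s_{j+1}\oplus\mathbb Re_j\qquad(A\in\mathfrak s).$$
On this subspace let $\pi^j_\varepsilon(\gamma)$ act by
$$X\longmapsto\sigma_{\sqrt2\varepsilon}(\gamma)\,X\,\sigma_{-\sqrt2\varepsilon}(\gamma)^{-1},$$
using lifts of determinant $\pm1$ that are continuous in $\varepsilon$. On the orthogonal complement let it act as $\rho_0(\gamma)$. The tangent cocycle of this curve at $\varepsilon=0$ is $(u_0,u_0)\wedge e_j$. Taking adjugates of matrices shows that $\kappa_j\pi^j_\varepsilon\kappa_j=\pi^j_{-\varepsilon}$.

**Lemma 1.** *There is a smooth family $\rho_p:\hat\Gamma\to\mathrm{SO}(V)$, for $p=(t,\varepsilon)$ near $0$ in $\mathbb R^n\times\mathbb R^{n-1}$, with these properties.*

1. *$\rho_{t,0}$ acts by $\operatorname{Ad}\sigma_{t_i}$ on $\mathfrak s_i$ and fixes the $e_j$.*
2. *The tangent cocycle at $(t,0)$ in the direction $\varepsilon_j$ is $(u_{t_j},u_{t_{j+1}})\wedge e_j$.*
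3. *On the $\varepsilon_j$-axis, $\rho_p=\pi^j_{\varepsilon_j}$.*
4. *Conjugation by $\kappa_j$ changes the sign of $\varepsilon_j$. If $\varepsilon_j=0$, then $\rho_p$ commutes with $\iota_j$.*

*Proof.* By Poincaré duality, $H^2(\hat\Gamma,\mathfrak{so}(V))$ is dual to the space of vectors in $\mathfrak{so}(V)$ on which $\hat\Gamma$ acts, via $\rho_0$, by the orientation character. Such a vector is fixed by $\Gamma$. By Zariski density it is fixed by all of $\mathrm{PGL}_2(\mathbb R)$, so it is zero.

This $H^2$ is the cokernel of the differential of the defining relator of $\hat\Gamma$. Hence $\operatorname{Hom}(\hat\Gamma,\mathrm{SO}(V))$ is a manifold near $\rho_0$, and its tangent vectors are the group cocycles.

Choose a chart centred at $\rho_0$ in which the finite group generated by the $\kappa_j$ and $\iota_j$ acts linearly. In this chart let $f(t)$ be the representation in (1), and let $v_j(t)$ be the tangent vector in (2). Set
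$$\rho_{t,\varepsilon}=f(t)+\sum_j\Big(\pi^j_{\varepsilon_j}+\varepsilon_j\big(v_j(t)-v_j(0)\big)\Big).$$
Properties (1)–(3) are immediate. Both $\kappa_j$ and $\iota_j$ fix $f(t)$ and every summand except the $j$-th. On that summand, $\kappa_j$ changes the sign of $\varepsilon_j$. This gives (4). ∎

From now on we restrict $\rho_p$ to $\Gamma$.

**Lemma 2.** *There are continuous $\rho_p$-equivariant maps $\Psi_p:\mathrm{PSL}_2(\mathbb R)\to\mathrm{GL}(V)$, smooth in $p$, with $\Psi_0=\tau$, such that $\Psi_p(x)|_{W^0}$ is isometric and*
$$\Psi_p(x)^{-1}\Psi_p(xa_s)=A_p^+(x,s)\oplus A^0_p(x,s)\oplus A^-_p(x,s)$$
*on $W^+\oplus W^0\oplus W^-$. If an isometry commutes with $\tau$ and conjugates $\rho_p$ to $\rho_{p'}$, then it conjugates $\Psi_p$ to $\Psi_{p'}$.*

*Proof.* Choose a continuous compactly supported function $\chi$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. Start with the equivariant map
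$$x\longmapsto\sum_\gamma\chi(\gamma^{-1}x)\,\rho_p(\gamma)\,\tau(\gamma^{-1}x).$$
Its cocycle is close to $\tau(a_s)$. By (D1) it has a dominated splitting close to $W^+\oplus W^0\oplus W^-$. Compose with the inverses of the projections from these three bundles to $W^+,W^0,W^-$.

The form now pulls back on $W^0$ to $\langle R\,\cdot,\cdot\rangle$, with $R$ self-adjoint and close to the identity. Compose on $W^0$ with $R^{-1/2}$. Each step commutes with the conjugations in the statement. ∎

In particular, $A_p^0$ is orthogonal, and the cocycles have the symmetries in Lemma 1(4).

For $\varepsilon=0$ the maps can be described explicitly. Let $\zeta_i$ be the orientation-preserving homeomorphism of $\mathbb{RP}^1$ conjugating $\sigma_0$ to $\sigma_{t_i}$. Given $x$, choose $g_i\in\mathrm{SL}_2(\mathbb R)$ sending $\infty,0$ to $\zeta_i(x\infty),\zeta_i(x0)$. Uniqueness of dominated splittings, together with continuity in $t$ for the signs, gives
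$$\Psi_{t,0}(x)E_i\in\mathbb R_{>0}\operatorname{Ad}_{g_i}E,\qquad \Psi_{t,0}(x)H_i=\operatorname{Ad}_{g_i}H,\qquad\Psi_{t,0}(x)e_j=e_j.\tag{3}$$

Thus $A^0_{t,0}=\mathrm{Id}$ and $A^+_{t,0}$ is diagonal. The logarithm of its $i$-th entry is an additive cocycle with periods $\ell_{t_i}(\gamma)$. Differentiating gives a smooth one-parameter family of additive cocycles $\lambda_t$ with periods $\ell_t'(\gamma)$. Put $L_t(\mu)=\bar\lambda_t(\mu)$. By (1) there is a constant $K$ such that
$$|L_t(\mu)|\le K,\qquad K^{-1}\le\partial_tL_t(\mu)\le K\tag{4}$$
for all $\mu$ and all small $t\in\mathbb R$.

## 4. The expanding block

**Proposition 3.** *There is $T>0$ such that, for all small $p$ with every $\varepsilon_j\neq0$, all minors of all the matrices $A_p^+(x,T)$ in the basis $(E_i)$ are positive.*

*Proof.* By Lemma 1(4), $A_p^+$ is even in each $\varepsilon_j$. Its $(i,l)$ and $(l,i)$ entries vanish when $\varepsilon_j=0$ for some $j$ with $i\le j<l$. These entries are therefore smooth multiples of $\prod_{i\le j<l}\varepsilon_j^2$.

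Let $D$ be the diagonal matrix with $i$-th entry $\prod_{j<i}\varepsilon_j^2$. It follows that, as $p\to0$,
$$DA_p^+(x,s)D^{-1}\longrightarrow e^sN(x,s)$$
uniformly in $x$, where $N$ is an upper unipotent cocycle. Its entries $N_{j,j+1}$ are additive cocycles.

We compute their periods on the $\varepsilon_j$-axis. There $\rho_p$ commutes with the exchange of $\mathfrak s_j$ and $\mathfrak s_{j+1}$. So over the closed orbit of $\gamma$, the vectors $E_j+E_{j+1}$ and $E_j-E_{j+1}$ are eigenvectors of $A_p^+$. Their eigenvalues are
$$\exp\tfrac12\big(\ell_{\sqrt2\varepsilon_j}(\gamma)+\ell_{-\sqrt2\varepsilon_j}(\gamma)\big)\qquad\text{and}\qquad\exp\ell_0(\gamma).$$
The $(j,j+1)$ entry is half their difference, so $N_{j,j+1}$ has period $\ell_0''(\gamma)/2$. By (1) and (Av), there is $T_0$ with $N_{j,j+1}(x,T_0)\ge1$ for all $x$ and $j$.

Call a minor with rows $I$ and columns $J$ *admissible* if $I\le J$ componentwise. We claim that for large $k$, all admissible minors of $N(x,kT_0)$ are positive.

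This matrix is a product of $k$ unipotent factors from a compact set. Replace each factor by its bidiagonal part. The $(i,l)$ entry of the product is $O(k^{l-i})$ and changes by $O(k^{l-i-1})$. So the minor changes by $O(k^{w-1})$, where $w=\sum J-\sum I$.

Let $\mathsf S$ be the upper shift matrix. By Cauchy–Binet, the minor of the bidiagonal product is at least the corresponding minor of $(1+\mathsf S)^k$. That minor is asymptotic to $k^w$ times the minor of $\exp\mathsf S$. The last is positive, since $\exp \mathsf S$ is a rescaled Pascal matrix. This proves the claim.

Put $T=kT_0$. For small $p$, write $A_p^+(x,T)=LD'U$ with $L$ lower unipotent, $D'$ positive diagonal and $U$ upper unipotent. Then $DUD^{-1}\to N(x,T)$, so the admissible minors of $U$ are positive for small $p$. The same argument with $D^{-1}$ in place of $D$ applies to the transpose of $L$; we take $k$ large enough for both. By Cauchy–Binet, every minor of $LD'U$ is positive. ∎

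## 5. The neutral block

Call $j\in\{1,\dots,n-1\}$ the *link* between $j$ and $j+1$. We switch the links on, by making $\varepsilon_j$ positive, in the order
$$1,3,\dots,n-1,\quad 2,4,\dots,n-2.$$
At each stage, the links that are on group $\{1,\dots,n\}$ into intervals, called *clusters*.

Given unit vectors $\theta^j\in\mathbb R^2$, we define vectors of $W^0$ recursively. Start with $h_{\{i\}}=H_i$. When link $j$ joins a cluster $C$ on its left to a cluster $C'$ on its right, put
$$w_j=e_j+\theta^j_1h_C+\theta^j_2h_{C'},\qquad h_{C\cup C'}=-\theta^j_2h_C+\theta^j_1h_{C'}.\tag{5}$$
The $w_j$, in the above order, span a flag of isotropic subspaces of dimensions $1,\dots,n-1$. Given closed arcs $I_j$ of the unit circle, let $\mathcal K^0$ be the compact set of these flags with $\theta^j\in I_j$.

**Proposition 4.** *There are arbitrarily small $t\in\mathbb R^n$ and closed arcs $I_j$ of length less than $\pi$, with $I_j\subset\{\theta_2>\theta_1\}$ for odd $j$, such that the following holds.*

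*For every neighbourhood $\mathcal U$ of $\mathcal K^0$, there are arbitrarily small $\varepsilon$, with all $\varepsilon_j>0$, for which $A^0_{t,\varepsilon}$ has a dominated splitting into lines. At every point of $M$, the first $n-1$ lines span a flag in $\mathcal U$.*

For $d=7$ there is a single link. In that case Lemma 5(b),(c) and Step 4 below are not needed.

### A three-dimensional lemma

Write $\mathbb R^{2,1}=\mathbb R^2\oplus\mathbb Re$, and let $J$ be the rotation of $\mathbb R^2$ by $\pi/2$. For unit vectors $\theta^\pm\in\mathbb R^2$ that are not antipodal, put
$$b=J\,\frac{\theta^++\theta^-}{1+\theta^+\cdot\theta^-},\qquad \nu=b+(b\cdot\theta^+)e.$$
Then
$$\nu=J\theta^++(b\cdot\theta^+)(e+\theta^+)=J\theta^-+(b\cdot\theta^+)(e-\theta^-).\tag{6}$$
So $\nu$ is a unit vector orthogonal to $e+\theta^+$ and $e-\theta^-$. If $\theta^\pm$ lie in a closed sector $\Sigma$ of angle $\vartheta<\pi$, then $b\in J\Sigma$ and $1\le|b|\le\sec(\vartheta/2)$.

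**Lemma 5.** *Let $B_\varepsilon$ be a smooth family of cocycles in $\mathrm O(2,1)$ with $B_0=\mathrm{Id}$ and $\partial_\varepsilon B|_{0}=z\wedge e$, where $z$ is an $\mathbb R^2$-valued additive cocycle. Suppose all $\bar z(\mu)$ lie in the interior of a closed sector $\Sigma$ of angle less than $\pi$. Fix $T$ large. Then for small $\varepsilon>0$ the following hold, with errors uniform in $\mu$.*

*(a) $B_\varepsilon$ has a dominated splitting into the lines spanned by $e+\theta^+(x)$, $\nu(x)$ and $e-\theta^-(x)$, where $\theta^\pm(x)\in\Sigma$. The section $\nu$ is invariant.*

*(b) $\int(b_1\hat z_1+b_2\hat z_2)\,d\mu=O(\varepsilon)$.*

*(c) Suppose $\Sigma\setminus\{0\}\subset\{\theta_2>\theta_1\}$. Put $P=(\hat z_1+\hat z_2)/\sqrt2$ and $Q=(\hat z_2-\hat z_1)/\sqrt2$. Then*
$$\frac13\Big|\int P\,d\mu\Big|-15\int Q\,d\mu-O(\varepsilon)\ \le\ \int(b_2\hat z_2-b_1\hat z_1)\,d\mu\ \le\ \sup|P|.$$

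*Proof.* By (Av), $\hat z$ takes values in a compact subset of the interior of $\Sigma$. On the circle of null lines $\mathbb R(e+\theta)$, the map $B_\varepsilon(x,T)$ acts by
$$\theta\longmapsto\theta+\varepsilon T\big(\hat z-(\hat z\cdot\theta)\theta\big)+O(\varepsilon^2).\tag{7}$$
It maps the arc $I=\Sigma\cap S^1$ into its interior, and its inverse does the same for $-I$. Applying (D2) in $\mathrm{PSL}_2(\mathbb R)\cong\mathrm{SO}_0(2,1)$ proves (a).

For (b), take the $e$-component of $\nu(x)=B_\varepsilon(x,T)\nu(\phi_Tx)$ and integrate.

For (c), let $f_+=(1,1)/\sqrt2$ and $f_-=Jf_+$. Then $\hat z=Pf_++Qf_-$ with $Q>0$. Write
$$\theta^\pm=\tanh(\alpha\pm\beta)f_++\operatorname{sech}(\alpha\pm\beta)f_-.$$
The pair $(\alpha,\beta)$ stays in a compact set depending only on $\Sigma$. With $k=\cosh\beta/\cosh\alpha$, we find
$$b=-kf_++\tanh\alpha\,f_-,\qquad b_2\hat z_2-b_1\hat z_1=P\tanh\alpha-Qk.$$
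This gives the upper bound.

For the lower bound, apply (7) to $\theta^+$ and to $-\theta^-$. The difference between the values of $(\alpha,\beta)$ at $x$ and at $\phi_Tx$ is $\varepsilon T(\alpha',\beta')+O(\varepsilon^2)$, where
$$\alpha'=-Q\cosh\alpha\sinh\beta,\qquad\beta'=P-Q\sinh\alpha\cosh\beta.$$
The corresponding differences of $\beta$ and of $\beta\tanh\alpha$ have integral zero, because $\mu$ is invariant. Hence, up to $O(\varepsilon)$,
$$\int P=\int Q\sinh\alpha\cosh\beta,\qquad\int P\tanh\alpha=\int QR,$$
where
$$R=\frac{\sinh^2\alpha\cosh\beta+\beta\sinh\beta}{\cosh\alpha}\ge0.$$

If $|\beta|\ge3$ then $k\le R/2$. Otherwise $k\le\cosh3<11$. So $k\le R/2+11$ in all cases. Also $|\sinh\alpha|\cosh\beta\le R+k$. Therefore, up to $O(\varepsilon)$,
$$\Big|\int P\Big|\le\int Q\,(\tfrac32R+11),\qquad \int(P\tanh\alpha-Qk)\ge\int Q\,(\tfrac12R-11).$$
Combining these gives the lower bound. ∎

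### Proof of Proposition 4

For small $r>0$ and $1\le k\le m$, put
$$c_k=r^{2^{1-k}},\qquad t_{2k-1}=c_k-r,\qquad t_{2k}=c_k+r.$$
Thus $c_1=r$ and $c_k=c_{k+1}^2$. Below, $K$ denotes constants independent of $r$, which may change from line to line.

**Step 1: the inductive data.** For a cluster $C$, let $V_C$ be the sum of the $\mathfrak s_i$ with $i\in C$ and of the lines $\mathbb Re_j$ for the links inside $C$. By Lemma 1(4), $A^0_p$ preserves each $V_C\cap W^0$. It also fixes $e_j$ whenever link $j$ is off. We maintain the following property.

> When $q$ links are on, $A_p^0$ has a dominated splitting into $q$ lines, a bundle $Z$, and $q$ further lines. The bundle $Z$ has an invariant orthonormal frame. It consists of the $e_j$ for the links that are off, and one spacelike section $\nu_C$ with values in $V_C$ for each cluster $C$.

If $j$ is the link just to the right of $C$, define
$$z_C^+(x,s)=\big\langle\partial_{\varepsilon_j}A_p^0(x,s)\,e_j,\ \nu_C(x)\big\rangle .$$
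Define $z_C^-$ in the same way using the link just to the left. Statements about $z_C^\pm$ apply whenever the relevant link exists. These are additive cocycles, because $e_j$ and $\nu_C$ are invariant.

Initially $Z=W^0$ and $\nu_{\{i\}}=H_i$. On a closed orbit with $\gamma x=xa_\ell$, the full cocycle at time $\ell$ equals $\Psi_p(x)^{-1}\rho_p(\gamma)\Psi_p(x)$. Differentiate this in $\varepsilon_j$ at $\varepsilon=0$. The two terms containing the derivative of $\Psi_p$ cancel in $z^\pm_{\{i\}}$, since $A^0_{t,0}=\mathrm{Id}$. By Lemma 1(2), (2) and (3), the remaining term is $\ell'_{t_i}(\gamma)$. Hence initially
$$\bar z^\pm_{\{i\}}=L_{t_i}.\tag{8}$$

**Step 2: switching on one link.** Let link $j$ join $C$ to $C'$, and vary $\varepsilon_j$ near $0$. By (D1) the splitting persists. By Lemma 1(4), its middle bundle is the sum of a rank-three bundle in $V_{C\cup C'}$ and of line bundles for the other clusters and the other links that are off.

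Project the old frame orthogonally to the new middle bundle and apply Gram–Schmidt. The resulting unit sections of the line bundles are invariant. On the rank-three bundle we obtain cocycles $B_{\varepsilon_j}$ in $\mathrm O(2,1)$ with $B_0=\mathrm{Id}$.

The symmetry $\kappa_j$ shows that the derivative of $B$ at $0$ has the form $z\wedge e$. The derivative of the frame contributes only a coboundary to $z$, so
$$\bar z=(\bar z_C^+,\ \bar z_{C'}^-).$$

Suppose that these averages lie in the interior of a sector $\Sigma_j$ of angle less than $\pi$ which depends only on $r$. We verify this in Steps 3 and 4. Then Lemma 5(a) restores the inductive property, with $\nu_{C\cup C'}=\nu$. Moreover,
$$\bar z^-_{C\cup C'}(\mu)=\int b_1\,\hat z^-_C\,d\mu+o(1),\qquad \bar z^+_{C\cup C'}(\mu)=\int b_2\,\hat z^+_{C'}\,d\mu+o(1).\tag{9}$$

To see this, note that $\nu_{C\cup C'}=b_1\nu_C+b_2\nu_{C'}+(b\cdot\theta^+)e_j+o(1)$. While $\varepsilon_j=0$, the cocycle commutes with $\iota_j$ and $\kappa_j$. So the derivative in the left link has no component along $\nu_{C'}$ or $e_j$, and the derivative in the right link has none along $\nu_C$ or $e_j$. This gives (9). The data of the other clusters change by $o(1)$.

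Here and below, $o(1)$ is uniform in $\mu$. It can be made smaller than any prescribed positive function of $r$ by taking, at each step, first $T$ large and then $\varepsilon_j$ small. Since $b$ is bounded in terms of $r$, fact (Av) lets us replace a cocycle under an integral in (9) by any cocycle with the same averages.

**Step 3: the odd links.** For $j=2k-1$, equation (8) gives $\bar z=(L_{c_k-r},L_{c_k+r})+o(1)$. By (4), these vectors lie in the interior of a closed sector $\Sigma_j$ that depends only on $r$ and satisfies $\Sigma_j\setminus\{0\}\subset\{\theta_2>\theta_1\}$.

In Lemma 5(c) we have $\int P=\sqrt2L_{c_k}+O(r)$, $\int Q=O(r)$ and $\sup|P|\le K$. Let $C_k=\{2k-1,2k\}$. By (9) and Lemma 5(b), both $\bar z^+_{C_k}$ and $-\bar z^-_{C_k}$ equal $\frac12\int(b_2\hat z_2-b_1\hat z_1)\,d\mu+o(1)$. Therefore
$$K^{-1}|L_{c_k}|-Kr\ \le\ \pm\bar z^\pm_{C_k}\ \le\ K,\qquad|\bar z^+_{C_k}+\bar z^-_{C_k}|\le r.\tag{10}$$

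**Step 4: the even links.** Let $D_k=\{1,\dots,2k\}$. We prove by induction on $k<m$ that
$$K^{-1}|L_0|-Kc_k\ \le\ \bar z^+_{D_k}\ \le\ K\tag{11}$$
and that link $2k$ can then be switched on. For $k=1$, inequality (11) follows from (10) and (4).

Assume (11), and put $c=c_{k+1}$, so that $r\le c_k=c^2$. Link $2k$ joins $D_k$ to $C_{k+1}$. By (10), (11) and (4), its averages satisfy, for small $r$,
$$\bar z_1\ge-Kc^2,\qquad-\bar z_2\ge-Kc^2,$$
$$\bar z_1-\bar z_2\ \ge\ K^{-1}(|L_0|+|L_c|)-Kc^2\ \ge\ K^{-1}c .$$
So we may take $\Sigma_{2k}$ to be the fourth quadrant enlarged by an angle $Kc$. Then $b_1,b_2\ge-Kc$, $b_1+b_2\ge\frac12$ and $|b|\le2$.

If $k+1<m$, we must prove (11) for $D_{k+1}$. By (9), the last inequality in (10), and (Av), we have $\bar z^+_{D_{k+1}}=-\int b_2\hat z_2\,d\mu+O(r)$. Lemma 5(b) then gives
$$2\bar z^+_{D_{k+1}}=\int\big(b_1\hat z_1+b_2(-\hat z_2)\big)\,d\mu+O(r).$$

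Apply (Av) to the joint cocycle $(z,\lambda_0)$. By (10), (11) and (4), both $\hat z_1$ and $-\hat z_2$ lie pointwise between $K^{-1}|\hat\lambda_0|-Kc$ and $K$. The bounds on $b$ show that the integrand does too, with a new $K$. Since $\int|\hat\lambda_0|\,d\mu\ge|L_0(\mu)|$, this proves (11) for $k+1$.

**Step 5: conclusion.** Fix $r$ small and put $I_j=\Sigma_j\cap S^1$. Once all links are on, $Z$ is a line, so $A^0_p$ has a dominated splitting into lines.

At each step, up to $o(1)$, the earlier lines are unchanged and the new dominating line is spanned by $e_j+\theta^+_1\nu_C+\theta^+_2\nu_{C'}$. By (6), $\nu_{C\cup C'}$ differs from $-\theta_2^+\nu_C+\theta_1^+\nu_{C'}$ by a bounded multiple of this vector, again up to $o(1)$. Modulo the earlier lines, this is the recursion (5). All coefficients are bounded in terms of $r$. So the flag lies in $\mathcal U$ if the $\varepsilon_j$ are chosen successively small enough. ∎

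## 6. A transverse flag

Fix $t$ and arcs $I_j$ as in Proposition 4. Let $\mathcal K$ be the set of full flags $F$ of $V$ of the form
$$F^k=\Psi_{t,0}(x)\,U^k\quad(k\le n),\qquad F^{n+k}=\Psi_{t,0}(x)\,(W^+\oplus U_0^k)\quad(k\le n-1),$$
completed by $F^{d-k}=(F^k)^\perp$. Here $x\in\mathrm{PSO}(2)$, $U_0\in\mathcal K^0$, and $U$ is a flag of $W^+$ whose subspaces have nonnegative Plücker coordinates. The set $\mathcal K$ is compact.

**Proposition 6.** *Some full flag of $V$ is transverse to every flag in $\mathcal K$.*

*Proof.* Call two isotropic subspaces $\Pi,\Pi'$ of the same dimension *opposite* if the form pairs them nondegenerately. In that case there are isometries
$$\Pi^\perp/\Pi\cong(\Pi\oplus \Pi')^\perp\cong \Pi'^\perp/\Pi'.$$
Isotropic subspaces containing $\Pi$ and $\Pi'$ respectively are opposite exactly when their images in this space are opposite.

**Step 1: coordinates.** Write elements of $\mathfrak s_i$ as $\begin{pmatrix}-Y_i&X_i\\-Z_i&Y_i\end{pmatrix}$, and let $e_j^*$ be the coordinate along $e_j$. The dual quadratic form takes the value $\beta^2-4\alpha\gamma$ on $\alpha X_i+\beta Y_i+\gamma Z_i$, and the value $-1$ on $e_j^*$.

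After changing coordinates on each $\mathfrak s_i$ by an element of $\mathrm{PSL}_2(\mathbb R)$, we may assume that every $\zeta_i$ fixes $0$ and $\infty$. In (3), write $g_i=\begin{pmatrix}u_i&u_i'\\v_i&v_i'\end{pmatrix}$, normalized by $u_i^2+v_i^2=1$. In the coordinates $(X_i,Y_i,Z_i)$,
$$N_i:=\operatorname{Ad}_{g_i}E=(u_i^2,\,u_iv_i,\,v_i^2),\qquad \operatorname{Ad}_{g_i}H=-(2u_iu_i',\ u_iv_i'+v_iu_i',\ 2v_iv_i').$$

The points $[u_i:v_i]=\zeta_i(x\infty)$ are all $0$, or all $\infty$, or all in one component of $\mathbb{RP}^1\setminus\{0,\infty\}$. So the numbers $\mathsf a=u_1u_2$ and $\mathsf b=v_1v_2$ satisfy $\mathsf{ab}\ge0$ and $\mathsf a^2+\mathsf b^2>0$.

**Step 2: the middle dimensions.** On the seven-dimensional space $V_{C_1}=\mathfrak s_1\oplus\mathfrak s_2\oplus\mathbb Re_1$, consider the covectors
$$\varphi_1=X_1+Z_2,\qquad\varphi_2=X_2-Z_1,\qquad\varphi_3=Y_1+Y_2+\sqrt2\,e_1^*.$$
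They are isotropic and pairwise orthogonal. Let
$$w=\Psi_{t,0}(x)w_1=e_1+\theta_1\operatorname{Ad}_{g_1}H+\theta_2\operatorname{Ad}_{g_2}H,\qquad\theta\in I_1.$$
Expanding, and using $u_iv_i'-v_iu_i'=1$, gives
$$(\varphi_1\wedge\varphi_2)(N_1,N_2)=\mathsf a^2+\mathsf b^2,$$
$$(\varphi_1\wedge\varphi_2\wedge\varphi_3)(N_1,N_2,w)=(\sqrt2-\theta_1-\theta_2)\,\mathsf a^2+(\sqrt2+\theta_1+\theta_2)\,\mathsf b^2+2(\theta_2-\theta_1)\,\mathsf{ab}.$$
Both are positive, because $\theta$ is a unit vector with $\theta_2>\theta_1$.

Define $\varphi_1^k,\varphi_2^k,\varphi_3^k$ in the same way on each $V_{C_k}$. Let $G^1\subset\dots\subset G^{n+m}$ be spanned successively by the vectors dual to
$$\varphi_1^1,\varphi_2^1,\dots,\varphi_1^m,\varphi_2^m,\ \varphi_3^1,\dots,\varphi_3^m .$$
By the two formulas above, $G^i$ is opposite to $F^i$ for $n\le i\le n+m$ and all $F\in\mathcal K$.

Within $V_{C_k}$, the isometry between the two one-dimensional quotients sends $\Psi_{t,0}(x)h_{C_k}$ to a unit vector $y_k$ in a fixed line. Since $\mathrm{PSO}(2)\times I_{2k-1}$ is connected, $y_k$ does not depend on $F$. The space $(G^{n+m})^\perp/G^{n+m}$ has orthonormal basis $y_1,\dots,y_m,e_2,e_4,\dots,e_{n-2}$. In this space, the remaining isotropic subspaces of $F$ are given by (5) for the even links, starting from $h_{C_k}=y_k$.

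For each even $j$ fix $\vartheta^j\in I_j$. Continue $G$ by the recursion
$$w_j'=e_j-\vartheta_1^jh'_C-\vartheta_2^jh'_{C'},\qquad h'_{C\cup C'}=-\vartheta_2^jh'_C+\vartheta_1^jh'_{C'},\qquad h'_{C_k}=y_k.$$
At the first even link, $\langle w_j,w_j'\rangle=-1-\theta^j\cdot\vartheta^j\ne0$, because $I_j$ has length less than $\pi$. By (6), the resulting isometry of quotients identifies $h_{C\cup C'}$ with $h'_{C\cup C'}$, and it fixes the other basis vectors. So the same argument applies at every later link.

Complete $G$ by $G^{d-i}=(G^i)^\perp$. We have shown that
$$F^i\cap G^{d-i}=0\qquad\text{for }n\le i\le d-n\text{ and }F\in\mathcal K.\tag{12}$$
By compactness, (12) also holds for every full flag near $G$. It remains to obtain transversality in the other dimensions by a small perturbation. The perturbed flag need not be isotropic.

**Step 3: making minors positive.** Let $0<\eta\ll\delta\ll1$ and $|\omega_k|\le\delta$. For $i=2k-1$, define
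$$\psi_i=\varphi_1^k+\delta(Z_i+X_{i+1})+\sum_{l>2k}\eta^{(l-i)^2}(X_l+Z_l),$$
$$\psi_{i+1}=\varphi_2^k+\omega_kZ_{i+1}+\sum_{l>2k}\eta^{(l-i-1)^2}(X_l+Z_l).$$
We claim that, for all $x$ and $q$, every minor of the matrix $(\psi_i(N_l))_{i,l}$ formed from its first $q$ rows and any $q$ columns is positive.

The matrix is block upper triangular, with diagonal blocks
$$\begin{pmatrix}u_i^2+\delta v_i^2&v_{i+1}^2+\delta u_{i+1}^2\\-v_i^2&u_{i+1}^2+\omega_kv_{i+1}^2\end{pmatrix}.$$
Each block has a positive first row. Its determinant is positive for small $\delta$, by Step 2 and compactness. Adding a bounded multiple of row $2k-1$ to row $2k$ makes the matrix upper triangular without changing the minors in question.

Recall that $(X_l+Z_l)(N_l)=1$. So for fixed $\delta$, the new $(i,l)$ entry with $l\ge i$ lies between two positive constant multiples of $\eta^{\mathsf w(i,l)}$. Here $\mathsf w(i,l)=(l-i)^2$, except that $\mathsf w(2k-1,2k)=0$. For $i<i'\le l'<l$,
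$$\mathsf w(i,l)+\mathsf w(i',l')-\mathsf w(i,l')-\mathsf w(i',l)\ \ge\ 2(i'-i)(l-l')-1\ >\ 0.$$
Thus undoing an inversion in a nonzero term of a minor lowers its exponent of $\eta$. The diagonal term therefore dominates as $\eta\to0$, which proves the claim.

By Cauchy–Binet and the nonnegativity of the Plücker coordinates, it follows that
$$\psi_1,\dots,\psi_q\ \text{ are linearly independent on }F^q\qquad(q\le n,\ F\in\mathcal K).\tag{13}$$

**Step 4: restoring incidence.** Let $\mathcal G$ be the Gram matrix of $\psi_1,\dots,\psi_n$ for the dual form. At $\eta=0$ it is block diagonal, with blocks
$$\begin{pmatrix}-8\delta&-2\delta\omega_k\\-2\delta\omega_k&-4\omega_k\end{pmatrix}$$
of determinant $4\delta\omega_k(8-\delta\omega_k)$.

Put $\omega_k=\delta$ for $k\ge2$. For small $\eta$, the determinant of $\mathcal G$ has opposite signs at $\omega_1=\delta$ and $\omega_1=-\delta$. Choose $\omega_1$ between them with $\det\mathcal G=0$. By the singular value decomposition, $\mathcal G=\mathsf P\mathsf Q^{\mathsf T}$ for $n\times(n-1)$ matrices $\mathsf P,\mathsf Q$ of norm $\|\mathcal G\|^{1/2}=O(\sqrt\delta)$. Put
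$$\psi_i'=\psi_i+\sum_j\mathsf P_{ij}e_j^*,\qquad\psi_i''=\psi_i+\sum_j\mathsf Q_{ij}e_j^*.$$
Then $\langle\psi_i',\psi_l''\rangle=0$ for all $i,l$.

For $q\le n$, let $\tilde G^q$ be spanned by the vectors dual to $\psi_1'',\dots,\psi_q''$. Let $\tilde G^{d-q}$ be the common kernel of $\psi_1',\dots,\psi_q'$. The orthogonality just obtained says that $\tilde G^n\subset\tilde G^{d-n}$, so these subspaces form a partial flag.

This partial flag converges to the corresponding part of $G$ as $\delta\to0$. So for small $\delta$ it extends to a full flag $\tilde G$ close enough to $G$ to satisfy (12).

For $q\le n$, the $e_j^*$ vanish on $F^q$. Hence (13) gives both $F^q\cap\tilde G^{d-q}=0$ and $(F^q)^\perp\cap\tilde G^q=0$. Therefore $\tilde G$ is transverse to every flag in $\mathcal K$. ∎

## 7. Proofs of the theorems, and sharpness

**Proof of Theorem B.** Choose $t$ and the arcs $I_j$ by Proposition 4, with $t$ small enough for Proposition 3. Let $\tilde G$ be given by Proposition 6. The flags transverse to $\tilde G$ form an open neighbourhood $\mathcal O$ of $\mathcal K$.

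Now choose $\mathcal U$ and $\varepsilon$ small, as in Proposition 4, and put $p=(t,\varepsilon)$. Then $A_p^0$ has a dominated splitting into lines. By Proposition 3 and (D2), so does $A_p^+$, and its flag has positive Plücker coordinates. So does $A_p^-$, since the invariant form identifies it with the dual of $A_p^+$. The splitting $W^+\oplus W^0\oplus W^-$ is itself dominated. By (D3), $\rho_p$ is Borel Anosov.

Its limit flags satisfy $F^{d-k}=(F^k)^\perp$, because $\rho_p$ is orthogonal. As $\varepsilon\to0$, the maps $\Psi_{t,\varepsilon}$ converge to $\Psi_{t,0}$ uniformly on $\mathrm{PSO}(2)$. So by (D3) the limit set lies in $\mathcal O$ once $\mathcal U$ and $\varepsilon$ are small enough. ∎

**Proof of Theorem A.** We use the combination theorem of Dey–Kapovich–Leeb [DKL, Theorem 1.3]. Suppose $\Gamma_1,\Gamma_2$ are residually finite Borel Anosov subgroups, and every limit flag of $\Gamma_1$ is transverse to every limit flag of $\Gamma_2$. Then some finite-index subgroups $\Gamma_1',\Gamma_2'$ generate a Borel Anosov group isomorphic to $\Gamma_1'*\Gamma_2'$.

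Let $\Gamma_1$ be the image of the representation in Theorem B. Anosov representations have finite kernel, so $\Gamma_1\cong\pi_1(S)$. The flags transverse to its limit set form a nonempty open set. Choose two transverse flags in this set. Let $\Gamma_2$ be generated by an element of $\mathrm{SL}(d,\mathbb R)$ with distinct positive eigenvalues having these as its attracting and repelling flags. The combination theorem gives the required subgroup $\pi_1(S')*\mathbb Z$. ∎

Finally we show that no counterexample exists for $d\le6$. For $d\neq5$ the next statement is Dey's theorem [D], and the idea of joining an element to its inverse is his. The proof below uses the oriented relative positions of [ST], lifted to a double cover. It is included for completeness, with no claim of priority.

**Proposition 7.** *If $d\not\equiv0,\pm1\pmod8$, every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ is virtually free or virtually a closed surface group.*

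*Proof.* Suppose the group is neither. Its boundary contains a circle [BK] and is not equal to that circle [CJ, Ga]. So there is a circle of pairwise transverse flags, all transverse to one further flag.

Let $B_0$ be the group of upper triangular matrices with positive diagonal, and let $F_0$ be the flag it fixes. We may assume that the further flag is fixed by the lower unipotent group $N^-$. The circle is then $n(s)F_0$, with $n:\mathbb R/2\pi\mathbb Z\to N^-$ continuous.

The path $u(s)=n(s)^{-1}n(s+\pi)$, for $0\le s\le\pi$, joins $u(0)$ to $u(0)^{-1}$ within the intersection of $N^-$ and the open Bruhat cell. The components of that cell are the contractible sets $B_0wB_0$, where $w\in\mathrm{SO}(d)$ is an antidiagonal signed permutation matrix [ST, Appendix A].

Pass to the connected double cover of $\mathrm{SL}(d,\mathbb R)$. The contractible subgroups $B_0$ and $N^-$ lift to it canonically. The components of the preimage of the open cell are the sets $B_0\tilde wB_0$, one for each lift $\tilde w\in\mathrm{Spin}(d)$ of such a matrix $w$. The lifted path lies in one component and joins an element to its inverse. Hence $\tilde w^2=1$ for some $\tilde w$.

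An involution in $\mathrm{SO}(d)$ lifts to an element of square $1$ only if the dimension of its $(-1)$-eigenspace is divisible by $4$. For an antidiagonal involution, this dimension is $\lfloor d/2\rfloor$ or $\lceil d/2\rceil$. Thus $d\equiv0,\pm1\pmod8$. ∎
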